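\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[authoryear,round]{natbib}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\uh}{\hat u}
\newcommand{\ut}{\tilde u}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\lp}{\preccurlyeq}

\title[The coherence time of stochastic KdV solitons]{The coherence time of solitary waves in the Korteweg-de Vries equation with fluctuating damping}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A Korteweg-de Vries (KdV) soliton subject to multiplicative noise of strength $\sigma$ sheds radiation and eventually loses its shape. We follow the soliton through its whole life for the scalar It\^o noise $\sigma u\,\mathrm{d}W$. We prove that its coherence time is $(\frac95+o(1))\sigma^{-2}\log(1/\sigma)$ in probability as $\sigma\to0$. Up to any fixed fraction of this time, its inverse width is the geometric Brownian motion $\exp(\frac23\sigma W-\frac{10}{27}\sigma^2t)$, with a relative error that is a positive power of $\sigma$. Over this period almost all of the energy passes into the radiation field. The proof takes its collective coordinates from the ground state of the Lax operator, and shows that the radiation cannot form new solitons that catch up with the wave.
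\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

Solitons of the Korteweg-de Vries equation keep their shape indefinitely, and the integrability of the equation lets them recover it even after collisions \citep{GGKM67}. In a random environment the wave radiates and its parameters drift, and one would like to know for how long it can still be called a soliton. We answer this question for the model of fluctuating damping \citep{Herman90,CG21},
\begin{align}
\ud u=(6uu_x-u_{xxx})\ud t+\sigma u\ud W,\qquad x\in\R,
\label{e.skdv}
\end{align}
where $W$ is a scalar Brownian motion and the equation is read in the It\^o sense. We write the soliton family as
\[
\uh_{k,\xi}(x)=-2k^2\sech^2(k(x-\xi))
\]
and take $u(0)=\uh_{1,0}$. Other initial solitons are covered by scaling. The energy satisfies $\int u^2\ud x=\mu(t)^2\int u(0)^2\ud x$, where $\mu(t)=\exp(\sigma W-\frac12\sigma^2t)$.

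\citet{CG21} reduced \eqref{e.skdv} formally to equations for the amplitude, width and location of the wave. Their reduced wave has constant width and amplitude proportional to $\mu$. They proposed a threshold criterion for the loss of coherence and tested it numerically. \citet{Garnier01} had earlier used the perturbed scattering transform to derive diffusion laws for the soliton parameter, including one for a spatially uniform multiplier. \citet{WH24} developed higher-order formal modulation equations, and their simulations suggested that the wave can be tracked for exponentially long times.

The rigorous results in the literature concern spatially correlated noise and keep the radiation small in $L^2$. The exit estimates of \citet{dBD09} apply on times that are small compared with $\sigma^{-2}$. \citet{WH25} allow large deterministic changes of the amplitude on times $o(\sigma^{-2}/\log(1/\sigma))$, and they identify the growing $L^2$ norm of the radiation as the obstacle to going further. The closest result to ours is that of \citet{HZ26}. They measure the speed by the eigenvalue of the Lax operator and justify a closed equation for speed and position. Their stopped estimates hold up to a small multiple of $\sigma^{-2}$, and the soliton survives with probability tending to one on times $o(\sigma^{-2})$.

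For \eqref{e.skdv} we go beyond all multiples of $\sigma^{-2}$ and find the time at which the soliton breaks down. Fix a window size $R\ge4$ and a tolerance $0<\vartheta\le\vartheta_0$, where $\vartheta_0$ is an absolute constant specified in Section~\ref{s.time}. We call the wave \emph{coherent on $[0,t]$} if there are a continuous function $k>0$ and a continuous non-decreasing function $y$, starting from $(k,y)=(1,0)$, such that throughout $[0,t]$
\begin{align}
\|u-\uh_{k,y}\|_{L^2(|x-y|\le R/k)}\le\vartheta k^{3/2}.
\label{e.coh}
\end{align}
The right-hand side is a fixed fraction of the norm of the soliton. The \emph{coherence time} $\tau_c$ is the supremum of such $t$. Unlike the criterion of \citet{CG21}, this definition does not refer to a reduced model.

\begin{theorem}\label{t.main}
Let $0<\varepsilon\le\frac12$ and
\[
K(t)=\exp\left(\tfrac23\sigma W(t)-\tfrac{10}{27}\sigma^2t\right).
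\]
There is $c=c(\varepsilon)>0$ such that the following holds on an event whose probability tends to one as $\sigma\to0$.
\begin{itemize}
\item[(a)] There is a Lipschitz function $\xi$ with $\xi(0)=0$ such that, for all $t\le(\frac95-\varepsilon)\sigma^{-2}\log(1/\sigma)$,
\[
\|u-\uh_{K,\xi}\|_{L^2(x\ge\xi-\sigma^{-c}/K)}\le\sigma^cK^{3/2},
\]
and $|\xi'/(4K^2)-1|\le\sigma^c$ at almost all of these times.
\item[(b)] $\tau_c\le(\frac95+2\varepsilon)\sigma^{-2}\log(1/\sigma)$.
\end{itemize}
In particular, $\sigma^2\tau_c/\log(1/\sigma)\to9/5$ in probability.
\end{theorem}

The constant has a simple interpretation. A soliton of inverse width $K$ adjusts its shape in a time $K^{-3}$, while the noise distorts it in a time $\sigma^{-2}$. These times meet at $K=\sigma^{2/3}$, that is, when $\frac{10}{27}\sigma^2t=\frac23\log(1/\sigma)$.

Part (a) shows that for weak noise the width is not constant, and that the amplitude is proportional to $\mu^{4/3}e^{-2\sigma^2t/27}$. The share of the energy held by the soliton is $K^3/\mu^2=e^{-\sigma^2t/9}$, which is deterministic and falls to about $\sigma^{1/5}$. The radiation therefore has enough energy to form solitons much faster than the original one. Most of our work goes into showing that no such soliton reaches the wave.

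We rely on several established ideas. The Lax eigenvalue serves as a modulation parameter in \citet{KM77}, \citet{Garnier01} and \citet{HZ26}. The Miura map is used for soliton stability by \citet{MV03} and \citet{BK15}. Exponential weights and moving cut-offs go back to \citet{Kato83}, \citet{PW94} and \citet{MM01}. Appendix~\ref{a.transport} combines a Weyl function identity familiar from \citet{Kotani84} with a microscopic conservation law in the spirit of \citet{KV19}.

Section~\ref{s.cc} introduces the collective coordinates. Section~\ref{s.stage} follows the wave over a small fraction of its life, using a bound on the radiation that is proved in Section~\ref{s.rad}. Section~\ref{s.time} iterates this result and proves Theorem~\ref{t.main}, and Section~\ref{s.concl} discusses what remains open. The deterministic estimates are collected in the appendices.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
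\section{Method of spectral collective coordinates}
\label{s.cc}

We work in the class $\mathcal K$ of real functions with $e^{ax}u\in H^\infty(\R)$ for $0\le a\le1$. Appendix~\ref{a.exist} shows that \eqref{e.skdv} has global solutions in this class. We write $\|\cdot\|$ for the $L^2$ norm. The letters $c,C$ and the symbol $\lesssim$ refer to absolute constants unless we say otherwise.

For a functional $F(u)$, let $\dot F$ be its derivative along the deterministic KdV flow, including any explicit dependence on time. Let $D^iF=\partial_\alpha^iF(\alpha u)|_{\alpha=1}$. Since $u/\mu$ is differentiable in time, It\^o's formula gives
\begin{align}
\ud F=\dot F\ud t+\sigma DF\ud W+\tfrac12\sigma^2D^2F\ud t.
\label{e.ito}
\end{align}
We call the last two terms the It\^o terms.

Let $H=H_u=-\partial_x^2+u$. Denote its negative eigenvalues by $-\kappa_1^2<-\kappa_2^2<\cdots$ and its normalised real eigenfunctions by $\psi_j$. Missing $\kappa_j$ are set to zero. We use the inequalities
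\begin{align}
\sum\kappa_j^3\le\frac3{16}\int u^2,\qquad
\sum\kappa_j^5\lesssim\int|u|^3,\qquad
\int\left(\tfrac12u_x^2+u^3\right)\ge-\frac{32}5\sum\kappa_j^5.
\label{e.LT}
\end{align}
The first two are Lieb-Thirring inequalities \citep{LT76}. The third follows from the trace formulae of \citet{ZF71}, and we need it only for $u\in C_c^\infty$.

Along the KdV flow the $\kappa_j$ are constant, and for a weight $\chi(t,x)$
\begin{align}
\frac{\ud}{\ud t}\int\chi u^2=\int(\chi_t+\chi_{xxx})u^2-\int\chi_x(3u_x^2+4u^3).
\label{e.kato}
\end{align}
Solutions of $Hg=zg$ are propagated by $g_t=(2u+4z)g_x-u_xg$. Differentiation then gives
\begin{align}
(|g|^2)_t+\partial_xj[g]=0,\qquad j[g]=2u|g|^2-4|g_x|^2-8(\operatorname{Re}z)|g|^2.
\label{e.flux}
\end{align}
This applies to each $\psi_j$, for which $j[\psi_j]=(\psi_j^2)_{xx}-6\psi_{j,x}^2+6\kappa_j^2\psi_j^2$.

We also need a local estimate. Suppose that $I$ is an interval of length $1/a$ with $\int_I|u|\le ca$. Then
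\begin{align}
\sup_I\left(|g|+a^{-1}|g_x|\right)\lesssim a^{1/2}\|g\|_{L^2(I)}+a^{-3/2}\|Hg\|_{L^2(I)}.
\label{e.local}
\end{align}
Indeed, the left side is $\lesssim a^{1/2}\|g\|_{L^2(I)}+a^{-1}\|g_{xx}\|_{L^1(I)}$, and the contribution of $ug$ to $g_{xx}$ can be absorbed.

Our collective coordinates are
\[
\kappa=\kappa_1,\qquad \phi=\av{x},\qquad\text{where }\av{g}=\int g\psi^2\ud x,\quad\psi=\psi_1>0.
\]
With $r=\psi_x/\psi$ we have $u=r_x+r^2-\kappa^2$. We measure the radiation by the Darboux transform
\begin{align}
\ut=-r_x+r^2-\kappa^2=2r^2-2\kappa^2-u,
\label{e.darboux}
\end{align}
which vanishes for a soliton. The operators $H_u+\kappa^2$ and $H_{\ut}+\kappa^2$ are the two products of $\partial_x-r$ with its adjoint. Hence $H_{\ut}$ has the spectrum of $H_u$ with $-\kappa^2$ removed \citep{Deift78}. Along the KdV flow $r_t=(2r^3-6\kappa^2r-r_{xx})_x$. This equation is odd in $r$, so $\ut$ also solves the KdV equation. Moreover $\|\ut\|^2=\|u\|^2-\frac{16}3\kappa^3$, and \eqref{e.flux} gives
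\begin{align}
\dot\phi=4\kappa^2-2\av{\ut}.
\label{e.phidot}
\end{align}

All our estimates are polynomial in a large parameter $P$. We write $X\lp Y$ for $X\le P^CY$. We call $u\in\mathcal K$ \emph{regular} if
\[
\|u\|^2\le P,\qquad\kappa\ge P^{-2/5},\qquad\kappa_2\le P^{-2},
\]
and we set
\[
\|g\|_{\xi,L}^2=\int e^{(x-\xi)/L}g^2\ud x,\qquad J_L=\|\ut\|^2_{\phi,L}.
\]

\begin{lemma}\label{l.cc}
There is an absolute power $L_0\ge P^3$ of $P$ such that the following holds for regular $u$ and $L\ge L_0$.
\begin{itemize}
\item[(a)] $\av{e^{|x-\phi|/L}}\le2$ and $\av{\ut^2}\lp J_L$.
\item[(b)] $|D\phi|+|D^2\phi|\lp1$, $\;|DJ_L|\lp J_L^{1/2}+J_L$ and $|D^2J_L|\lp1+J_L$.
\item[(c)] If $P^{-1}\le k\le P$ and $e=\|u-\uh_{k,\xi}\|_{\xi,L}\le P^{-C}$ with $C$ large enough, then $|\kappa-k|+|\phi-\xi|+J_L^{1/2}\lp e$.
\item[(d)] If $J_L\le P^{-C}$ with $C$ large enough, then $\|u-\uh_{\kappa,\phi}\|_{\phi,L}\lp J_L^{1/2}$.
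\end{itemize}
\end{lemma}

The proof is in Appendix~\ref{a.cc}. We now derive the equation for $\kappa$. From $(r\psi^2)_x=(3r^2-\kappa^2-\ut)\psi^2$ and \eqref{e.darboux},
\begin{align}
\av{r^2}=\tfrac13(\kappa^2+\av{\ut}),\qquad
u=\tfrac23\psi^{-2}(r\psi^2)_x-\tfrac43\kappa^2-\tfrac13\ut.
\label{e.ident}
\end{align}
First-order perturbation theory gives $D\kappa^2=-\av u=\frac43\kappa^2+\frac13\av{\ut}$. At second order, $\frac12D^2\kappa^2=\|u-\av u\|_*^2$, where for $\av g=0$
\[
\|g\|_*^2=\int g\psi\,(H+\kappa^2)^{-1}(g\psi)\ud x=\int\psi^{-2}\Big(\int_{-\infty}^xg\psi^2\Big)^2\ud x.
\]
The second expression shows that $\|\psi^{-2}(r\psi^2)_x\|_*^2=\av{r^2}$. The first, with the spectral gap, shows that $\|\ut-\av{\ut}\|_*^2\lp\av{\ut^2}$. For $J_L\le1$ we conclude from \eqref{e.ident} that $\frac12D^2\kappa^2=\frac4{27}\kappa^2+O(P^CJ_L^{1/2})$. Since $\frac12(\frac4{27}-\frac89)=-\frac{10}{27}$, formula \eqref{e.ito} becomes
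\begin{align}
\ud\log\kappa=\left(\tfrac23+O(P^CJ_L^{1/2})\right)\sigma\ud W-\left(\tfrac{10}{27}+O(P^CJ_L^{1/2})\right)\sigma^2\ud t.
\label{e.kappa}
\end{align}

To control $J_L$ we need a lower bound for the flux in \eqref{e.kato} that does not assume a small solution. The next lemma, proved in Appendix~\ref{a.flux}, says that only bound states can carry energy quickly to the right.

\begin{lemma}\label{l.flux}
Let $h>0$ and $S_h=\sum_{\kappa_j>h}\kappa_j^5\psi_j^2$. If $\theta>0$ and $|\theta_x|\le ch\theta$, then
\[
\int\theta(3u_x^2+4u^3)\ge c\int\theta(u_x^2+|u|^3)-C\int\theta(S_h+h^2u^2)
\]
for every $u\in H^\infty$ with $\int\theta(u^2+u_x^2)<\infty$.
\end{lemma}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{KdV equation with weak multiplicative noise}
\label{s.stage}

We divide the life of the soliton into finitely many stages. After each stage we cut off the old radiation and rescale. This section treats one stage. Here and in Section~\ref{s.rad} the noise strength is denoted by $s$, so that $\mu=\exp(sW-\frac12s^2t)$, and
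\[
T=s^{-2}\log P,\qquad\ell=P^{10/27}.
\]
For an absolute constant $b\ge3$, chosen below, we call a triple $(u,k,\xi)$ with $u\in\mathcal K$ \emph{$s$-prepared} if
\begin{align}
\|u\|^2\le P^{1/2},\qquad\kappa_2\le P^{-b},\qquad\|u-\uh_{k,\xi}\|^2_{\xi,L_0}\le s^{5/4}.
\label{e.prep}
\end{align}

\begin{proposition}\label{p.stage}
There are absolute constants $b$ and $A$ with the following property. Let $s\le P^{-A}$, let $(u(0),k,\xi_0)$ be $s$-prepared with $|\log k|\le\frac1{100}\log P$, and put $K=k\exp(\frac23sW-\frac{10}{27}s^2t)$. With probability tending to one as $P\to\infty$, uniformly in $s$ and the data, the following holds.
\begin{itemize}
\item[(a)] There is a Lipschitz function $\xi$ with $\xi(0)=\xi_0$ such that on $[0,T]$
\[
\Big|\frac{\xi'}{4K^2}-1\Big|+\Big|\frac\kappa K-1\Big|+|\phi-\xi|+\|u-\uh_{K,\xi}\|_{\xi,L_0}\le s^{1/6}.
\]
\item[(b)] There is a smooth cut-off $0\le\zeta\le1$, determined by the initial data and equal to one for $x\ge\xi(T)-s^{-2}P^{-1/10}$, such that
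\[
\big(\ell^2\zeta(\ell x)u(T,\ell x),\ \ell\kappa(T),\ \phi(T)/\ell\big)
\]
is $s$-prepared.
\end{itemize}
\end{proposition}

The proof occupies the rest of this section. Throughout, $A$ is taken larger than all other exponents that occur.

\subsection{The collective coordinates}
Testing $H$ with the ground state of $\uh_{k,\xi_0}$ shows that $u(0)$ is regular. Put $J=J_{L_0}$. By Lemma~\ref{l.cc}(c), $J(0)\le s$ and $|\kappa(0)-k|+|\phi(0)-\xi_0|\le s^{1/2}$. Let $N(t)$ be the integral of the It\^o terms of $\phi$. Let $\tau$ be the minimum of $T$ and the first time at which one of
\begin{align}
\begin{gathered}
|sW|<\tfrac1{100}\log P,\qquad|\log(\kappa/K)|<s^{1/5},\qquad|N(t)-N(\lfloor t\rfloor)|<s^{1/2},\\
J<s^{1/2},\qquad\kappa_2<P^{-2}
\end{gathered}
\label{e.stop}
\end{align}
fails. The solution is regular up to time $\tau$.

Define $\xi$ as $\xi_0+\int_0^t\dot\phi$ plus the piecewise linear interpolation of $N(\cdot\wedge\tau)$ at the integers. By \eqref{e.phidot} and Lemma~\ref{l.cc}(a), for $t\le\tau$,
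\[
|\xi-\phi|\lesssim s^{1/2},\qquad|\xi'-4\kappa^2|\lp s^{1/4}.
\]
Together with Lemma~\ref{l.cc}(d), this gives (a) up to time $\tau$.

It also shows that the soliton crosses a slowly moving weight only once. Let $\theta>0$ satisfy $|\theta'|\le\theta/L_0$, and let $0\le v\le P^{-2}$. Lemma~\ref{l.cc}(a) gives $\av{\theta(x-vt)}\lesssim\theta(\xi-vt)$, and $(\xi-vt)'\ge\kappa^2$. Hence
\begin{align}
\int_0^\tau\kappa^2\av{\theta(x-vt)}\ud t\lesssim\int\theta\ud x.
\label{e.cross}
\end{align}

We next show that each of the first four conditions in \eqref{e.stop} fails at time $\tau$ with probability $o(1)$. For the first this is clear, since $s^2T=\log P$. For the second it follows from \eqref{e.kappa} and Doob's inequality, because the errors in the coefficients are $\lp s^{1/4}$. For the third we use Lemma~\ref{l.cc}(b) and the Burkholder-Davis-Gundy inequality with sixth moments. The probability of failure is $\lp s^3$ on each of the $O(T)$ unit intervals.

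For the fourth, apply \eqref{e.kato} and Lemma~\ref{l.flux} to $\ut$ with $h=P^{-2}$. The operator $H_{\ut}$ has no eigenvalue below $-h^2$, so for $t\le\tau$ and $L\ge L_0$
\begin{align}
\dot J_L\le L^{-1}(CP^{-4}-\dot\phi)J_L\le-(PL)^{-1}J_L.
\label{e.damp}
\end{align}
By Lemma~\ref{l.cc}(b), the drift of $J^2$ is at most $-P^{-C}J^2+s^2P^CJ\lp s^4$. Thus $\E J(\tau)^2\lp s^2$, and $J(\tau)=s^{1/2}$ has probability $\lp s$.

We shall also need the weight of length $L=\ell L_0$. Here $J_L(0)\le\|\ut(0)\|^2+J(0)\le2P$, and the drift of $J_L$ is at most $-(2PL)^{-1}J_L+s^2P^C$. Hence $\E[J_L(T)\mathbf 1_{\tau=T}]\lp s^2$. Outside an event of probability $o(1)$ we therefore have
\begin{align}
J_{\ell L_0}(T)\le s^{3/2}\quad\text{if }\tau=T.
\label{e.Jend}
\end{align}

\subsection{Secondary solitons}
Let $\delta=P^{-d}$ with $d\ge3$. Choose a smooth function $f$ supported in $[-4P^{-4},-\delta^2]$ such that
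\[
0\le f(-a^2)\le a^5,\qquad|f^{(i)}(-a^2)|\le C_ia^{5-2i},\qquad f(-a^2)=a^5\ \text{ for }2\delta\le a\le P^{-2}.
\]
For a weight $\omega$ put
\[
G_\omega=\Tr(\omega f(H))=\sum_{j\ge2}f(-\kappa_j^2)\int\omega\psi_j^2.
\]
We use the constant weight $1$ and the barrier
\begin{align}
\omega=\big(1+e^{-(x-X(t))/L_2}\big)^{-1},\qquad X(t)=\xi_0+L_2(\log P)^2+P^{-2}t.
\label{e.barrier}
\end{align}
The barrier starts ahead of the soliton, which soon overtakes it.

\begin{lemma}\label{l.rad}
There is an absolute constant $C_0$, independent of $d$, with the following property. For each $d$ there is a power $L_2\ge L_0\delta^{-2}$ of $P$ such that, if $A$ is large enough in terms of $d$, both weights satisfy
\[
\E G_\omega(\tau)\le P^{C_0}\big(G_\omega(0)+\delta^2\big).
\]
\end{lemma}

We prove this in Section~\ref{s.rad}. We now fix
\[
b=C_0+10,\qquad h=P^{-b-1},\qquad\delta^2=P^{-C_0-1}h^5.
\]
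By \eqref{e.LT} and \eqref{e.prep}, $G_1(0)\le P^{1/2-2b}$. If $\kappa_2(\tau)=P^{-2}$, then $G_1(\tau)\ge P^{-10}$. By Lemma~\ref{l.rad} this has probability $o(1)$. Hence $\tau=T$ with probability $1-o(1)$, which proves (a).

\subsection{Removing the old radiation}
From now on $\omega$ is the barrier. Initially $\omega\le e^{-(\log P)^2}e^{(x-\xi_0)/L_2}$, while $\|u\|_{\xi_0,L_2}\le\|u\|+\|u\|_{\xi_0,L_0}\lp1$. The representation
\begin{align}
\psi_j=-(2\kappa_j)^{-1}e^{-\kappa_j|\cdot|}*(u\psi_j)
\label{e.repr}
\end{align}
gives first $\|\psi_j\|_\infty\lp1$ and then $\|\psi_j\|_{\xi_0,L_2}\lp1$ for $\kappa_j\ge\delta$. Consequently $G_\omega(0)$ and $\int\omega u(0)^2$ are at most $\delta^2$. By Lemma~\ref{l.rad} and Markov's inequality, we may assume that $\tau=T$ and $G_\omega(T)\le h^5$.

Choose smooth $\zeta_1,\zeta_2$ with $\zeta_1^2+\zeta_2^2=1$ and derivatives $O(1/L_2)$, such that $\zeta_1=0$ for $x\le X(T)$ and $\zeta_1=1$ for $x\ge X(T)+L_2$. Set $\zeta=\zeta_1^2$, so that $\zeta\le2\omega(T)$. During the first $s^{-2}$ units of time the soliton already travels a distance $\gtrsim s^{-2}P^{-1/30}$, whereas $X(T)+L_2-\xi_0\le s^{-2}P^{-1}$. Thus $\zeta=1$ on the region stated in (b). We check the three conditions in \eqref{e.prep}.

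\emph{Energy.} The quantity $\mu^{-2}\int\omega u^2$ has no It\^o terms. By \eqref{e.kato} and Lemma~\ref{l.flux} at the level $P^{-2}$, its derivative is at most
\[
\mu^{-2}\Big((CP^{-4}-P^{-2})\int\omega_xu^2+C\kappa^5\av{\omega_x}\Big).
\]
The first term is negative, and $\kappa^3/\mu^2\le2k^3$. So \eqref{e.cross} yields
\[
\|\zeta u(T)\|^2\lesssim\mu(T)^2(k^3+\delta^2)\lesssim P^{-1+1/20}.
\]
Rescaling multiplies this by $\ell^3=P^{10/9}$, and the result is below $P^{1/2}$.

\emph{Second eigenvalue.} The IMS localisation formula gives
\[
H_{\zeta u}=\zeta_1H_u\zeta_1+\zeta_2(-\partial_x^2)\zeta_2-\zeta_{1,x}^2-\zeta_{2,x}^2
\ge-\sum_j\kappa_j^2\,(\zeta_1\psi_j)\otimes(\zeta_1\psi_j)-h^2.
\]
The terms with $\kappa_j\le h$ sum to an operator of norm at most $h^2$. The other terms with $j\ge2$ have total trace at most $2h^{-3}G_\omega(T)\le2h^2$. The term $j=1$ has rank one. Hence $\kappa_2(\zeta u)\le2h$, which after rescaling is below $P^{-b}$.

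\emph{Shape.} By \eqref{e.Jend} and Lemma~\ref{l.cc}(d), $\|u-\uh_{\kappa,\phi}\|^2_{\phi,\ell L_0}\lp s^{3/2}$ at time $T$. The same holds for $\zeta u$, since $(1-\zeta)\uh_{\kappa,\phi}$ is exponentially small. Rescaling turns $\ell L_0$ into $L_0$ and costs a power of $P$. This gives the last condition in \eqref{e.prep} and completes the proof of Proposition~\ref{p.stage}.\qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Bound states in the radiation field}
\label{s.rad}

We prove Lemma~\ref{l.rad}. The noise deepens a bound state at a rate set by the size of $u$ where the state is located. We show that bound states travel along straight lines and that, on average along these lines, $u$ is controlled by the bound states themselves.

In this section $\Pi$ stands for $(P/\delta)^C$ with varying absolute $C$. By \eqref{e.LT}, at most $\Pi$ eigenvalues have $\kappa_j\ge\delta/4$. By \eqref{e.repr}, their eigenfunctions are bounded by $\Pi$ in $W^{1,1}\cap W^{1,\infty}$. The following transport property is proved in Appendix~\ref{a.transport}.

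\begin{lemma}\label{l.transport}
Let $-2P^{-4}\le\lambda\le-\delta^2/2$ and $0<\eta\le\delta^2/4$, and put $v=-8\lambda-4|\lambda+i\eta|\in[0,8P^{-4}]$. There is a function $\Delta(x;u)$ such that, for regular $u$,
\[
|\Delta|+|D\Delta|+|D^2\Delta|\le(P/\eta)^C.
\]
Moreover, if $|\kappa_j^2+\lambda|\le\eta$ and $p\in C^1_b(\R)$, then along the KdV flow
\[
\Big|\frac{\ud}{\ud t}\int p(x+\Delta-vt)\psi_j^2\ud x\Big|\le\Pi\eta\|p'\|_\infty.
\]
\end{lemma}

We choose further powers of $P$ in the following order. First, $\eta$ is so small that $\Pi\eta^{1/16}\le\delta^2$ for all the $\Pi$ below. Next, $T_1$ is so large that $\eta T_1$ exceeds $L_0$ and the bound on $\Delta$. We then set
\[
L_1=\eta^{1/2}T_1,\qquad L_2=T_1/\eta.
\]
Finally, $s$ is so small that, over a time $T_1$, the It\^o terms of the auxiliary functionals below contribute at most $\eta$ in mean.

\subsection{The drift of $G_\omega$}
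For the constant weight, $\dot G_\omega=0$. For the barrier, \eqref{e.flux} gives for $j\ge2$
\[
\frac{\ud}{\ud t}\int\omega\psi_j^2\le\big(6\kappa_j^2+CL_2^{-2}-P^{-2}\big)\int\omega_x\psi_j^2\le0,
\]
so $\dot G_\omega\le0$.

To estimate $D^2G_\omega$ we use the Helffer-Sj\"ostrand formula \citep{Davies95}. It expresses $f(H)$ as $\pi^{-1}\int\bar\partial\tilde f(z)\mathcal R\ud^2z$, where $\mathcal R=(H-z)^{-1}$ and $\tilde f$ is a compactly supported extension of $f$ with $|\bar\partial\tilde f|\le\Pi|\operatorname{Im}z|^4$. We have $D^2\mathcal R=2\mathcal Ru\mathcal Ru\mathcal R$. The Hilbert-Schmidt norm of $u\mathcal R$ and the $L^2\to H^2$ norm of $\mathcal R$ are $\lp|\operatorname{Im}z|^{-1}$.

Put $q=\sqrt\omega\,u$. We commute one factor $\sqrt\omega$ through each outer resolvent, using $[\sqrt\omega,\mathcal R]=\mathcal R[H,\sqrt\omega]\mathcal R$. This gives
\[
\big|\Tr(\omega\mathcal Ru\mathcal Ru\mathcal R)-\Tr(\mathcal Rq\mathcal Rq\mathcal R)\big|\lp L_2^{-1}|\operatorname{Im}z|^{-4}.
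\]
Up to an error $\Pi/L_2$, the quantity $D^2G_\omega$ therefore equals
\[
\partial_\alpha^2\Tr f(H+\alpha q)\big|_{\alpha=0}
=\iint\frac{f'(\lambda)-f'(\lambda')}{\lambda-\lambda'}\Tr\big(E(\mathrm d\lambda)\,q\,E(\mathrm d\lambda')\,q\big),
\]
where $E$ is the spectral measure of $H$. Suppose that $\lambda=-\kappa_j^2$ with $j\ge2$, and that $\lambda'\ge\lambda$ or $\lambda'=-\kappa^2$. Then the quotient is $O(\kappa_j)$, and it vanishes if $\kappa_j\le\delta$. Up to symmetry, no other pairs contribute. Hence
\begin{align}
D^2G_\omega\lesssim\int\omega u^2\varrho+\delta^2,\qquad\varrho=\sum_{j\ge2,\ \kappa_j>\delta}\kappa_j\psi_j^2.
\label{e.hess}
\end{align}

We claim that, whenever $0\le t_1-t_0\le T_1$,
\begin{align}
\E\int_{t_0\wedge\tau}^{t_1\wedge\tau}\!\!\int\omega u^2\varrho\ud x\ud t\lesssim\E\int_{t_0\wedge\tau}^{t_1\wedge\tau}G_\omega\ud t+\delta^2PT_1.
\label{e.key}
\end{align}
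Summing \eqref{e.key} over consecutive intervals, and using \eqref{e.ito} and \eqref{e.hess}, we obtain for $t\le T$
\[
\E G_\omega(t\wedge\tau)\le G_\omega(0)+C\delta^2P\log P+Cs^2\int_0^t\E G_\omega(t'\wedge\tau)\ud t'.
\]
The constant $C$ is absolute and $s^2T=\log P$, so Gronwall's inequality gives Lemma~\ref{l.rad}.

It remains to prove \eqref{e.key}. We condition on the past at time $t_0<\tau$ and relabel this time as $0$. All time integrals below run over $[0,t_1\wedge\tau]$.

\subsection{Confinement of the bound states}
Take $O(1/\eta)$ smooth bump functions $0\le g_l\le1$ on the scale $\eta$, with bounded overlap, whose sum equals one on $[-P^{-4},-\delta^2]$. Each is supported within distance $\eta$ of a point $\lambda_l$ to which Lemma~\ref{l.transport} applies. Let $v_l$ and $\Delta_l$ be given by that lemma.

The operators $D^ig_l(H)$, $i\le2$, have trace norm at most $(P/\eta)^C$. The Helffer-Sj\"ostrand formula bounds their operator norms. To bound their ranks by $\Pi$, write $g_l=g_lg^2$, where $g=1$ on the support of $g_l$ and $g$ is supported below $-\delta^2/16$. Every term in the Leibniz rule then contains an undifferentiated factor.

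Let $\mathcal X$ be the set of integers $i$ such that, at time $0$, some eigenfunction with $\kappa_j\ge\delta/2$ exceeds $\eta^{1/8}$ in modulus somewhere on $[i,i+1]$. The $W^{1,1}$ bound shows that $\#\mathcal X\le\Pi\eta^{-1/8}$. It also shows that these eigenfunctions have total mass at most $\Pi\eta^{1/8}$ outside these intervals.

Choose a smooth $0\le p\le1$ that vanishes on these intervals and equals one at distance at least $L_1/2$ from $\mathcal X$, with $|p'|\lesssim1/L_1$ and $|p''|\lesssim1$. Consider
\[
F=\sum_l\Tr\big(p(x+\Delta_l-v_lt)\,g_l(H)\big).
\]
Since $|\Delta_l|\le\eta^{1/2}L_1$, we have $F(0)\le\Pi\eta^{1/8}$. Lemma~\ref{l.transport} gives $T_1|\dot F|\le\Pi\eta^{1/2}$. Hence $\E F(t\wedge\tau)\le\Pi\eta^{1/8}$ for $t\le T_1$.

Call $l$ occupied if $\Tr g_l(H)>0$ at time $0$. At most $\Pi$ indices are occupied. The sum of $\Tr g_l(H)$ over the other indices changes only through It\^o terms, so its mean stays below $\eta$.

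Enumerate as $x_i+v_it$, $i=1,\dots,M$, the lines that start in $\mathcal X$ and have the speed of an occupied index. Then $M\le\Pi\eta^{-1/8}$. Let $\Omega(t)$ be the set of points within distance $L_1$ of these lines. We have shown that the eigenfunctions in $\varrho$ have mean total mass at most $\Pi\eta^{1/8}$ outside $\Omega(t)$. At distance at least one from $\Omega$, we have $\psi_j^2\lesssim\|\psi_j\|_{L^2(\Omega^c)}\|\psi_j\|_{H^1}$. Therefore
\begin{align}
\E\Big[\mathbf 1_{t\le\tau}\int_{\operatorname{dist}(x,\Omega(t))\ge1}u^2\varrho\ud x\Big]\le\Pi\eta^{1/16}\le\delta^2.
\label{e.outside}
\end{align}

\subsection{The solution along the lines}
Put $S=\sum_{j\ge2,\,\kappa_j>\delta}\kappa_j^5\psi_j^2$. Let $\mathcal Mu(x)$ be the supremum of the averages of $|u|$ over intervals that start at $x$ and have length at most $1/\delta$. Fix $x$ and set $a^2=\delta^2+C\mathcal Mu(x)+S(x)^{1/3}$, with $C$ large.

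By \eqref{e.local}, every linear combination $g$ of eigenfunctions with $\kappa_j\le a$ satisfies $g(x)^2\lesssim a\|g\|^2$. Hence $\sum_{\kappa_j\le a}\psi_j(x)^2\lesssim a$. Splitting $\varrho$ at $\kappa_j=a$ gives
\begin{align}
\varrho\lesssim a^2+a^{-4}S\lesssim\delta^2+\mathcal Mu+S^{1/3}.
\label{e.rho}
\end{align}

To each line we attach the weights
\[
\varphi_i=\sech\frac{x-x_i-v_it}{L_1},\qquad\theta_i=\frac{\varphi_i}{1+\sum_m\varphi_m},\qquad\chi_i=\int_{-\infty}^x\theta_i.
\]
Then $\sum\theta_i\le1$ everywhere, and $\sum\theta_i\gtrsim1$ within distance one of $\Omega$. Also $|\partial_x^m\theta_i|\lesssim L_1^{-m}\theta_i$ for $m=1,2$. In particular $\theta_i$ varies by a bounded factor over distances $1/\delta$. So \eqref{e.rho}, Young's inequality and the maximal inequality in $L^3$ give
\begin{align}
\int\theta_iu^2\varrho\lesssim\int\theta_i\big(|u|^3+S+\delta^2u^2\big).
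\label{e.static}
\end{align}

The weight $\theta_i$ travels with speed $v_i$, except where lines cross. A change of variables shows that
\[
\iint|(\partial_t+v_i\partial_x)\theta_i|\le\sum_m|v_i-v_m|\iint\varphi_i|\partial_x\varphi_m|\lesssim ML_1.
\]
Thus $\partial_t\chi_i=-v_i\theta_i+e_i$, where $v_i\ge0$ and $\int\|e_i\|_\infty\ud t\lesssim ML_1$.

We integrate \eqref{e.kato} in time with $\chi=\chi_i\lesssim L_1$, and apply Lemma~\ref{l.flux} with $h=\delta$. Here $S_\delta=S+\kappa^5\psi^2$. By \eqref{e.cross} and $\theta_i\le\varphi_i$, the term $\kappa^5\psi^2$ contributes at most $\Pi L_1$. We obtain
\begin{align}
\E\iint\theta_i|u|^3\lesssim\E\iint\theta_i\big(S+\delta^2u^2\big)+\Pi ML_1.
\label{e.smooth}
\end{align}

Let $\omega_i=\omega(0,x_i)$. Then $\sum_i|\omega-\omega_i|\theta_i\lesssim MT_1/L_2\le\Pi\eta^{7/8}$. The functions $u^2\varrho$ and $S$ are bounded by $\Pi$ in $L^1$. In integrals against them, we may therefore exchange $\omega\sum\theta_i$ and $\sum\omega_i\theta_i$ at a cost $\delta^2$.

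Multiply \eqref{e.static} and \eqref{e.smooth} by $\omega_i$, sum over $i$, and add \eqref{e.outside}. The result is
\[
\E\iint\omega u^2\varrho\lesssim\E\iint\omega S+\delta^2PT_1+\Pi M^2L_1.
\]
The last term is at most $\Pi\eta^{1/4}T_1\le\delta^2T_1$. By \eqref{e.LT}, $\int\omega S\le G_\omega+C\delta^2P$. This proves \eqref{e.key}, and with it Lemma~\ref{l.rad}.\qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Coherence time}
\label{s.time}

We now prove Theorem~\ref{t.main}. In this section $c$ and the $O(\cdot)$ constants may depend on $\varepsilon$. Put $n=\log(1/\sigma)$. Fix an integer $N$ so large that
\[
\gamma=\frac{9/5-\varepsilon}N\le\min\Big(\frac\varepsilon2,\frac{5\varepsilon}{9A}\Big),
\]
and set $P=\sigma^{-\gamma}$ and $t_i=i\sigma^{-2}\log P$ for $0\le i\le N$. The function $\ell^{2i}u(t_i+\ell^{3i}t,\ell^ix)$ solves \eqref{e.skdv} with a new Brownian motion and with noise strength
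\[
s_i=\sigma\ell^{3i/2}\le\sigma^{5\varepsilon/9}\le P^{-A}.
\]
We call these variables the units of stage $i$. The rescaling preserves the increments of $\sigma W$ and of $\sigma^2t$. With probability tending to one,
\begin{align}
|\sigma W(t)|\le n^{2/3}\qquad\text{for }t\le3n\sigma^{-2}.
\label{e.good}
\end{align}

\subsection{Persistence}
We define solutions $u^i$ of \eqref{e.skdv} for $t\ge t_i$, all driven by $W$. Let $u^0=u$, which is $s_0$-prepared. Given $u^i$, apply Proposition~\ref{p.stage} in the units of stage $i$, conditionally on the past. Then start $u^{i+1}$ at time $t_{i+1}$ from $\zeta u^i(t_{i+1})$. Since $s_{i+1}\ge s_i$, this is $s_{i+1}$-prepared in the next units. Its parameter is $k=(1+o(1))\exp(\frac23\sigma W(t_{i+1}))$, which lies in the required range by \eqref{e.good}. As $N$ is fixed, all stages succeed with probability tending to one.

Join the functions $\xi$ of the stages into one continuous function by adding constants. In the units of stage $i$ the accumulated shift is $O(s_i^{1/6})$. The function $K$ of that stage agrees with the $K$ of the theorem up to a factor $1+O(s_i^{1/6})$. In these units $P^{-1/2}\le K\le P$, so $L_0K\ge P$. It follows that Theorem~\ref{t.main}(a) holds on $[t_i,t_{i+1}]$ with $u^i$ in place of $u$.

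It remains to show that the cuts are not felt near the soliton. We use the following bound, proved in Appendix~\ref{a.exist}.

\begin{lemma}\label{l.speed}
Let $u,u^\flat$ be solutions of \eqref{e.skdv} in $\mathcal K$ that agree on $x\ge Y$ at time $t_0$. Suppose that $\|u\|^2,\|u^\flat\|^2\le a^3\le1$ on $[t_0,t]$. Then at time $t$
\[
\int e^{a(x-Y)}(u-u^\flat)^2\ud x\le4e^{Ca^3(t-t_0)}.
\]
\end{lemma}

We apply it to $u^i$ and $u^{i+1}$ in the units of stage $i$, with $s=s_i$. From the end of that stage onwards, within the time range of \eqref{e.good}, both energies are at most $P^{1/2}P^{-1+o(1)}$. So we may take $a=P^{-1/8}$ and $Y=\xi(T)-s^{-2}P^{-1/10}$. On $x\ge\xi(T)-s^{-1}$, the squared $L^2$ norm of the difference is at most
\[
4\exp\big(-\tfrac12s^{-2}P^{-9/40}+Cns^{-2}P^{-3/8}\big)\le e^{-1/s}.
\]
In the original units the distance $s^{-1}$ becomes $s^{-1/3}\sigma^{-2/3}$. The points $Y_i=\xi(t_i)-\sigma^{-2/3}$ increase with $i$. Summing over the stages therefore gives
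\begin{align}
\|u(t)-u^i(t)\|_{L^2(x\ge Y_i)}\le\exp(-\sigma^{-c}),\qquad t_i\le t\le3n\sigma^{-2}.
\label{e.compare}
\end{align}
For $t\le t_N$ we have $K\ge\sigma^{2/3-10\varepsilon/27+o(1)}$. If $c$ is small, the half-line in part (a) is thus contained in $x\ge Y_i$ throughout stage $i$. This proves (a). The pair $(K,\xi)$ then satisfies \eqref{e.coh}, so $\tau_c\ge t_N$.

\subsection{Loss of coherence}
By analyticity, $\alpha\uh_{1,0}=\uh_{k,y}$ on an interval only if $(\alpha,k,y)=(1,1,0)$. By compactness, there are $c_0>0$ and finitely many functions $g\in C_c^\infty(1,2)$ with $\|g\|=1$ such that
\begin{align}
\max_g\Big|\int(\alpha\uh_{1,0}-\uh_{k,y})g\Big|\ge c_0\quad\text{whenever }|\alpha-1|+|k-1|+|y|=\tfrac12.
\label{e.sep}
\end{align}
For these parameters $(1,2)$ lies in the window $|x-y|\le4/k$. We set $\vartheta_0=c_0/10$.

Put $t_-=(\frac95+\varepsilon)n\sigma^{-2}$ and $t_+=(\frac95+2\varepsilon)n\sigma^{-2}$. Suppose that the wave is coherent on $[0,t_+]$, with parameters $(k,y)$.

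The continuous function $|k/K-1|+K|y-\xi|$ starts at zero. It cannot reach $\frac12$ on $[0,t_N]$, because part (a) and \eqref{e.coh} would then contradict the rescaled form of \eqref{e.sep} with $\alpha=1$. Since $y$ is non-decreasing, $y(t)\ge Y_N$ for all $t\ge t_N$.

In the original units, $u^N(t_N)$ has energy at most $P^{1/2}\ell^{-3N}=\sigma^{2-10\varepsilon/9-\gamma/2}$. For $t\in[t_-,t_+]$, \eqref{e.good} gives $\mu(t)^2/\mu(t_N)^2\le\sigma^{2\varepsilon-o(1)}$. With \eqref{e.compare} we conclude that
\begin{align}
\|u(t)\|^2_{L^2(x\ge Y_N)}\le\sigma^{2+\varepsilon/2},\qquad t_-\le t\le t_+.
\label{e.low}
\end{align}

Write $k_-=k(t_-)$, $y_-=y(t_-)$ and $\alpha(t)=\mu(t)/\mu(t_-)$. By \eqref{e.coh} and \eqref{e.low}, $k_-^3\lesssim\sigma^{2+\varepsilon/2}$. Since $\alpha(t_+)=o(1)$, there is a first time $t_*\in(t_-,t_+)$ at which
\[
|\alpha-1|+|k/k_--1|+k_-|y-y_-|=\tfrac12.
\]
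For $g$ as in \eqref{e.sep}, the function $g_-=k_-^{1/2}g(k_-(x-y_-))$ is supported in $x\ge Y_N$. On $[t_-,t_*]$ the equation and \eqref{e.low} give
\[
\Big|\frac{\ud}{\ud t}\int\frac u\alpha\,g_-\Big|=\frac1\alpha\Big|\int\big(ug_-'''-3u^2g_-'\big)\Big|\lesssim k_-^{3/2}\sigma^{2+\varepsilon/2}.
\]
This time interval has length at most $n\sigma^{-2}$. Hence
\[
\int\big(u(t_*)-\alpha(t_*)u(t_-)\big)g_-=o(k_-^{3/2}).
\]
We now use \eqref{e.coh} at the times $t_-$ and $t_*$. Then \eqref{e.sep} gives $c_0\le4\vartheta+o(1)$, a contradiction. Thus $\tau_c\le t_+$, which proves (b).\qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Conclusion}
\label{s.concl}

Under weak fluctuating damping a KdV soliton is described by one geometric Brownian motion, even when the radiation holds nearly all the energy. Coherence ends once the wave has become so broad that the noise changes its amplitude faster than it can adjust its width. To leading order, the time at which this happens depends neither on the window $R$ nor on the tolerance $\vartheta$.

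This also indicates where a reduction with independent amplitude and width is appropriate. The relevant noise strength for a wave of inverse width $k$ is $\sigma^2/k^3$. The simulations of \citet{CG21} start from $\sigma^2/k^3=2$, whereas Theorem~\ref{t.main} describes how a weakly forced soliton arrives in that regime.

Our proof is specific to scalar noise, and it does not cover the spatially correlated noise of \citet{dBD09}, \citet{WH25} and \citet{HZ26}. We have not computed the exponent $c$, and we do not describe the wake far behind the soliton. The fluctuations of $\tau_c$ about its leading order also remain open.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\appendix

\section{Estimates for the collective coordinates}
\label{a.cc}

We prove Lemma~\ref{l.cc}. Multiply $r_x+r^2=u+\kappa^2$ by the square of a cut-off and integrate by parts. This gives $\int_Ir^2\lp1$ on every unit interval $I$. Hence $\int_I|r_x|\lp1$ and $\|r\|_\infty\lp1$.

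Let $B(x)=\int_{-\infty}^x\psi^2$. The bound on $r$ implies $\psi^2\lp B(1-B)$. The spectral gap gives the Poincar\'e inequality $\av{g^2}-\av g^2\le P\av{g_x^2}$. Apply it to a ramp $g$ that rises from $0$ to $1$ on $[x,x+P^{-C}]$, an interval on which $\psi$ is comparable to $\psi(x)$. This yields $B(1-B)\lp\psi^2$.

Thus $\Lambda=\log(B/(1-B))$ satisfies $1\lp\Lambda_x\lp1$, and $\psi^2$ agrees with $e^{-|\Lambda|}$ up to factors $P^C$. Let $x_*$ be a maximum point of $\psi$, or any point with $\frac14\le B(x_*)\le\frac34$. In both cases $|\Lambda(x_*)|\lesssim\log P$. So, for some power $L_*$ of $P$,
\begin{align}
\psi(x)/\psi(y)\lp e^{-|x-y|/L_*}\qquad\text{for $y$ between $x_*$ and $x$}.
\label{e.kernel}
\end{align}
In particular $\psi\lp e^{-|x-x_*|/L_*}$ and $|\phi-x_*|\lp1$. This gives (a) if $L_0$ is a large enough power of $P$.

Below, the weighted norm means $\|\cdot\|_{x_*,L}$, which is equivalent to $\|\cdot\|_{\phi,L}$. By Young's inequality, integral operators with kernels bounded as in \eqref{e.kernel} have weighted norm $\lp1$. For $x>x_*$,
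\[
(r+\kappa)(x)=-\int_x^\infty u(y)\frac{\psi(y)}{\psi(x)}e^{-\kappa(y-x)}\ud y,
\]
and there is a mirror formula for $r-\kappa$ on $x<x_*$. These show that $\ut\in\mathcal K$.

\emph{Part (c).} Let $\psi_0$ be the ground state for $\uh_{k,\xi}$. Then $\|(H+k^2)\psi_0\|\lp e$, so the spectral gap gives $|\kappa-k|+\|\psi-\psi_0\|\lp e$. We may therefore take $x_*=\xi$. The decay of $\psi$ and $\psi_0$ then gives $|\phi-\xi|\lp e$. At the cost of a factor $P^C$ in $e$, we may now assume that $k=\kappa$.

Put $r_0=\psi_{0,x}/\psi_0$ and $q=u-\uh_{\kappa,\xi}$. The Wronskian identity reads
\[
(r-r_0)\psi\psi_0=\int_{-\infty}^xq\psi\psi_0=-\int_x^\infty q\psi\psi_0.
\]
Use the first integral for $x<\xi$ and the second for $x>\xi$. By \eqref{e.kernel}, $r-r_0$ has weighted norm $\lp e$. So does $\ut=2(r^2-r_0^2)-q$.

\emph{Part (d).} Let $x_*$ be a maximum point of $\psi$, and let $\psi_0,r_0$ belong to $\uh_{\kappa,x_*}$. Then $r-r_0$ vanishes at $x_*$ and satisfies $(r-r_0)_x=(r+r_0)(r-r_0)-\ut$. Hence
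\[
(r-r_0)(x)=-\int_{x_*}^x\frac{(\psi\psi_0)(x)}{(\psi\psi_0)(y)}\ut(y)\ud y.
\]
With no smallness assumption, we conclude that
\begin{align}
\|r-r_0\|_{x_*,L}+\|u-\uh_{\kappa,x_*}\|_{x_*,L}\lp J_L^{1/2}.
\label{e.forward}
\end{align}
If $J_L$ is small, part (c) gives $|\phi-x_*|\lp J_L^{1/2}$, and (d) follows.

\emph{Part (b).} Perturbation theory gives $|D\kappa|+|D^2\kappa|\lp1$. On $x>x_*$ put $\rho=r+\kappa$, which solves $\rho_x+\rho^2-2\kappa\rho=u$. Differentiating gives
\begin{align*}
(\partial_x+2r)D\rho&=u+2\rho D\kappa,\\
(\partial_x+2r)D^2\rho&=2\rho D^2\kappa+4D\kappa\,D\rho-2(D\rho)^2.
\end{align*}
The products $\psi^2D^i\rho$ vanish at $+\infty$, so $\partial_x+2r$ is inverted by $g\mapsto-\psi^{-2}\int_x^\infty g\psi^2$. By \eqref{e.kernel} and \eqref{e.forward}, the functions $\rho$, $D\rho$ and $D^2\rho$ are $\lp1$ pointwise and $\lp1+J_L^{1/2}$ in the weighted norm. The same holds on $x<x_*$ for $\rho=r-\kappa$.

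Since $\ut=2\rho^2\mp4\kappa\rho-u$ on the two sides, $D\ut$ and $D^2\ut$ have weighted norm $\lp1+J_L^{1/2}$. Integrating the pointwise bounds on $D^ir$, and using the normalisation of $\psi$, gives $|D^i\log\psi|\lp1+|x-x_*|$ for $i=1,2$. Hence $|D^i\phi|\lp1$. The bounds on $DJ_L$ and $D^2J_L$ now follow from the product rule.\qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Lower bound for the energy flux}
\label{a.flux}

We prove Lemma~\ref{l.flux}. First let $q\in C_c^\infty$ and $\Sigma=\sum\kappa_j(q)^5$. For $a>0$, consider the components $I$ of $\{q<-a^2/2\}$ that meet $\{q\le-a^2\}$.

If $|I|\le2\pi/a$, the Cauchy-Schwarz inequality gives $\int_Iq_x^2\mathbf 1_{a^2/2\le-q\le a^2}\gtrsim a^6|I|$. Otherwise $I$ contains $\gtrsim a|I|$ disjoint intervals of length $2\pi/a$. Each of these carries a test function of energy at most $-a^2/4$. By the min-max principle,
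\[
|\{q\le-a^2\}|\lesssim a^{-6}\int q_x^2\mathbf 1_{a^2/2\le-q\le a^2}+a^{-1}\#\{j:\kappa_j(q)\ge a/2\}.
\]
Integration against $a^5\ud a$ gives $\int q_-^3\lesssim\int q_x^2+\Sigma$, where $q_-=\max(-q,0)$.

Write $\mathcal F=\int(3q_x^2+4q^3)$. By \eqref{e.LT}, $\int q_x^2\le\mathcal F+C\Sigma$. Also $4\int|q|^3\le\mathcal F+8\int q_-^3$. Hence, for an absolute $c_1>0$,
\begin{align}
\int(3q_x^2+4q^3)\ge c_1\int(q_x^2+|q|^3)-C\Sigma.
\label{e.global}
\end{align}

We now localise. Let $I=[y,y+B/h]$ with a large constant $B$. Let $Z$ be the set of points within distance $1/h$ of the ends of $I$. Take $q=\chi u$, where the cut-off $\chi$ equals one on $I$, is supported in $I\cup Z$, and has $|\chi_x|\lesssim h$.

Choose $\chi_1^2+\chi_2^2=1$ with derivatives $O(h)$, such that $\chi_1$ is supported in $I$ and equals one on $I\setminus Z$. The IMS formula gives
\[
H_q+C_1h^2\ge\chi_1H_u\chi_1+\chi_2H_{q\mathbf 1_Z}\chi_2.
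\]
Let $\Phi(\lambda)=(\lambda+h^2)_-^{5/2}$, and let $H_I$ be $H_u$ on $I$ with Dirichlet conditions. By the min-max principle,
\[
\Tr\Phi(H_q+C_1h^2)\le\Tr\Phi(H_I)+\Tr\Phi(H_{q\mathbf 1_Z})\le\int_IS_h+C\int_Z|u|^3.
\]
For the last term we used \eqref{e.LT}. For the first we applied Jensen's inequality to each eigenfunction of $H_I$, which gives $\Tr\Phi(H_I)\le\Tr(\mathbf 1_I\Phi(H_u))$ because $\Phi$ is convex and non-negative.

Since $a^5\lesssim\Phi(C_1h^2-a^2)+h^2a^3$, another use of \eqref{e.LT} bounds $\Sigma$. With $e=u_x^2+|u|^3$, inequality \eqref{e.global} becomes
\[
\int_I(3u_x^2+4u^3)\ge c_1\int_Ie-C\int_Ze-C\int_{I\cup Z}(S_h+h^2u^2),
\]
with constants independent of $B$.

Multiply by $h\theta(y)/B$ and integrate over $y$. If $|\theta_x|\le ch\theta$ and $cB$ is small, then $\theta$ varies by a factor $1+O(cB)$ on $I\cup Z$. We obtain the lemma with the coefficient $c_1-C/B-CcB$ in front of $\int\theta e$. It remains to choose $B$ large and then $c$ small.\qed

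%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Transport of bound states}
\label{a.transport}

We prove Lemma~\ref{l.transport}. Write $\Pi'$ for $(P/\eta)^C$, and put $z=\lambda+i\eta$. Let $\Psi$ be the solution of $H\Psi=z\Psi$ that is square integrable at $+\infty$, and set $Q=\int_x^\infty|\Psi|^2$. The equation gives $\operatorname{Im}(\Psi_x\bar\Psi)=\eta Q$. So $\Psi$ has no zeros, and we can define
\[
m=\frac{\Psi_x}\Psi,\qquad\beta=\frac{|\Psi|^2}Q=\frac\eta{\operatorname{Im}m},\qquad V=2u-4|m|^2-8\lambda.
\]
With a suitable normalisation of $\Psi$, \eqref{e.flux} gives $Q_t=V|\Psi|^2$. Since $\beta=-(\log Q)_x$,
\begin{align}
\beta_t+(V\beta)_x=0.
\label{e.beta}
\end{align}
For $u=0$ these quantities take the values $m_0=-\sqrt{-z}$, $\beta_0=2\operatorname{Re}\sqrt{-z}\ge\delta$ and $V=v$.

Applying \eqref{e.local} on $[x,x+1/P]$ gives a bound that is uniform in $\eta$:
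\begin{align}
\beta(1+|m|^2)\lp1.
\label{e.betabound}
\end{align}
Since $\beta|m|\ge\eta$, it follows that $|m|+1/\beta\le\Pi'$. From $Q_x=-\beta Q$ we then get $|\Psi(y)/\Psi(x)|\le\Pi'e^{-(y-x)/\Pi'}$ for $y\ge x$.

The Riccati equation $m_x+m^2=u-z$ yields
\begin{gather*}
(m-m_0)(x)=-\int_x^\infty u(y)\frac{\Psi(y)}{\Psi(x)}e^{m_0(y-x)}\ud y,\\
Dm=-\Psi^{-2}\int_x^\infty u\Psi^2,\qquad D^2m=2\Psi^{-2}\int_x^\infty(Dm)^2\Psi^2.
\end{gather*}
Therefore
\[
\|\beta-\beta_0\|+\|V\beta-v\beta_0\|+\|D\beta\|_\infty+\|D^2\beta\|_\infty\le\Pi'.
\]

Let $\mathcal A$ denote convolution with $(2L)^{-1}e^{-|x|/L}$. By the Cauchy-Schwarz inequality we can choose $L=(P/\eta)^C$ so that
\begin{align}
|\mathcal A\beta-\beta_0|+|\mathcal A(V\beta)-v\beta_0|\le\eta.
\label{e.average}
\end{align}
Define
\[
\Delta=\beta_0^{-1}\big(\tfrac12\operatorname{sgn}(x)e^{-|x|/L}\big)*(\beta-\beta_0).
\]
This function satisfies the stated bounds. By \eqref{e.beta},
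\[
\beta_0\Delta_x=\beta-\mathcal A\beta,\qquad\beta_0\Delta_t=\mathcal A(V\beta)-V\beta.
\]
Write $g=\psi_j$. By \eqref{e.flux}, the derivative in the lemma equals
\[
\frac1{\beta_0}\int p'(x+\Delta-vt)\Big[\beta\big(j[g]-Vg^2\big)+(\beta_0-\mathcal A\beta)j[g]+\big(\mathcal A(V\beta)-v\beta_0\big)g^2\Big]\ud x.
\]
By \eqref{e.average}, the last two terms in the bracket have $L^1$ norm at most $\Pi\eta$. In the first term the potential cancels:
\[
j[g]-Vg^2=-4\big(g_x^2-|m|^2g^2\big)+8(\kappa_j^2+\lambda)g^2.
\]
The Wronskian identity $\Psi(g_x-mg)=-(z+\kappa_j^2)\int_x^\infty\Psi g$ and the Cauchy-Schwarz inequality give $\beta^{1/2}|g_x-mg|\le2\eta$. Together with \eqref{e.betabound}, this yields
\[
\beta\,\big|j[g]-Vg^2\big|\lp\eta\big(|g_x|+|g|+g^2\big).
\]
The right-hand side has integral at most $\Pi\eta$.\qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Existence and comparison of solutions}
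\label{a.exist}

As observed by \citet{CG21}, $U=u/\mu$ solves $U_t+U_{xxx}=6\mu(t)UU_x$. This equation conserves $\|U\|$. The classical energy method \citep{BS75} rests on the estimate
\[
\frac{\ud}{\ud t}\|U\|_{H^i}^2\le C_i\,\mu\|U_x\|_\infty\|U\|_{H^i}^2,
\]
and uses no time derivative of $\mu$. For $H^\infty$ data it gives a unique adapted $H^\infty$ solution, which exists as long as the $H^2$ norm stays bounded.

The KdV flow conserves $F=\int(u_{xx}^2+10uu_x^2+5u^4)$. Suppose that $\|u\|\le B$. By interpolation, $F+C_B$ is comparable to $1+\|u\|_{H^2}^2$ for a suitable constant $C_B$, and it bounds $|DF|+|D^2F|$ up to a constant factor. By \eqref{e.ito} and Gronwall's inequality, the $H^2$ norm almost surely does not blow up before $\|u\|$ reaches $B$. Since $\|u\|=\mu\|u(0)\|$ is locally bounded, the solution is global.

Following \citet{Kato83}, we repeat the energy estimates with the increasing weights $e^{2ax}/(1+\epsilon e^{2ax})$ and let $\epsilon\to0$. This shows that the class $\mathcal K$ is preserved.

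Finally we prove Lemma~\ref{l.speed}. The function $g=(u-u^\flat)/\mu$ solves $g_t+g_{xxx}=3((u+u^\flat)g)_x$. Put $\chi=e^{a(x-Y)}$, $Z^2=\int\chi g^2$ and $Z_1^2=\int\chi g_x^2$. Then $\sup\chi g^2\le2ZZ_1+aZ^2$, and
\begin{align*}
\frac{\ud}{\ud t}Z^2&=-3aZ_1^2+a^3Z^2-6\int\chi(u+u^\flat)g(g_x+ag)\\
&\le-3aZ_1^2+a^3Z^2+Ca^{3/2}(ZZ_1+aZ^2)^{1/2}(Z_1+aZ)\le Ca^3Z^2.
\end{align*}
Since $g(t_0)$ is supported in $x\le Y$, we have $\mu(t)Z(t_0)\le\|u(t)\|+\|u^\flat(t)\|\le2$. Gronwall's inequality completes the proof.\qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\begin{thebibliography}{99}

\bibitem[Bona and Smith(1975)]{BS75}
J.~L. Bona and R.~Smith. The initial-value problem for the Korteweg-de Vries equation. \emph{Philos. Trans. Roy. Soc. London Ser. A}, 278:555--601, 1975.

\bibitem[Buckmaster and Koch(2015)]{BK15}
T.~Buckmaster and H.~Koch. The Korteweg-de Vries equation at $H^{-1}$ regularity. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 32:1071--1098, 2015.

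\bibitem[Cartwright and Gottwald(2021)]{CG21}
M.~Cartwright and G.~A. Gottwald. A collective coordinate framework to study solitary waves in stochastically perturbed Korteweg-de Vries equations. arXiv:2104.04619, 2021.

\bibitem[Davies(1995)]{Davies95}
E.~B. Davies. \emph{Spectral Theory and Differential Operators}. Cambridge University Press, 1995.

\bibitem[de~Bouard and Debussche(2009)]{dBD09}
A.~de~Bouard and A.~Debussche. Soliton dynamics for the Korteweg-de Vries equation with multiplicative homogeneous noise. \emph{Electron. J. Probab.}, 14:1727--1744, 2009.

\bibitem[Deift(1978)]{Deift78}
P.~Deift. Applications of a commutation formula. \emph{Duke Math. J.}, 45:267--310, 1978.

\bibitem[Gardner et~al.(1967)]{GGKM67}
C.~S. Gardner, J.~M. Greene, M.~D. Kruskal, and R.~M. Miura. Method for solving the Korteweg-de Vries equation. \emph{Phys. Rev. Lett.}, 19:1095--1097, 1967.

\bibitem[Garnier(2001)]{Garnier01}
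J.~Garnier. Long-time dynamics of Korteweg-de Vries solitons driven by random perturbations. \emph{J. Stat. Phys.}, 105:789--833, 2001.

\bibitem[Herman(1990)]{Herman90}
R.~L. Herman. The stochastic, damped KdV equation. \emph{J. Phys. A}, 23:1063--1084, 1990.

\bibitem[Holmer and Zhang(2026)]{HZ26}
J.~Holmer and K.~Z. Zhang. A closed speed--position SDE for KdV solitons under multiplicative noise. arXiv:2611.37818, 2026.

\bibitem[Karpman and Maslov(1977)]{KM77}
V.~I. Karpman and E.~M. Maslov. Perturbation theory for solitons. \emph{Sov. Phys. JETP}, 46:281--291, 1977.

\bibitem[Kato(1983)]{Kato83}
T.~Kato. On the Cauchy problem for the (generalized) Korteweg-de Vries equation. In \emph{Studies in Applied Mathematics}, Adv. Math. Suppl. Stud. 8, pages 93--128. Academic Press, 1983.

\bibitem[Killip and Vi\c{s}an(2019)]{KV19}
R.~Killip and M.~Vi\c{s}an. KdV is well-posed in $H^{-1}$. \emph{Ann. of Math.}, 190:249--305, 2019.

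\bibitem[Kotani(1984)]{Kotani84}
S.~Kotani. Ljapunov indices determine absolutely continuous spectra of stationary random one-dimensional Schr\"odinger operators. In \emph{Stochastic Analysis}, pages 225--247. North-Holland, 1984.

\bibitem[Lieb and Thirring(1976)]{LT76}
E.~H. Lieb and W.~E. Thirring. Inequalities for the moments of the eigenvalues of the Schr\"odinger Hamiltonian and their relation to Sobolev inequalities. In \emph{Studies in Mathematical Physics}, pages 269--303. Princeton University Press, 1976.

\bibitem[Martel and Merle(2001)]{MM01}
Y.~Martel and F.~Merle. Asymptotic stability of solitons for subcritical generalized KdV equations. \emph{Arch. Ration. Mech. Anal.}, 157:219--254, 2001.

\bibitem[Merle and Vega(2003)]{MV03}
F.~Merle and L.~Vega. $L^2$ stability of solitons for KdV equation. \emph{Int. Math. Res. Not.}, pages 735--753, 2003.

\bibitem[Pego and Weinstein(1994)]{PW94}
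R.~L. Pego and M.~I. Weinstein. Asymptotic stability of solitary waves. \emph{Comm. Math. Phys.}, 164:305--349, 1994.

\bibitem[Westdorp and Hupkes(2024)]{WH24}
R.~W.~S. Westdorp and H.~J. Hupkes. Long-timescale soliton dynamics in the Korteweg-de Vries equation with multiplicative translation-invariant noise. \emph{Physica D}, 2024. arXiv:2307.15499.

\bibitem[Westdorp and Hupkes(2025)]{WH25}
R.~W.~S. Westdorp and H.~J. Hupkes. Stability of stochastically forced solitons in the Korteweg-de Vries equation. arXiv:2504.17407, 2025.

\bibitem[Zakharov and Faddeev(1971)]{ZF71}
V.~E. Zakharov and L.~D. Faddeev. Korteweg-de Vries equation: a completely integrable Hamiltonian system. \emph{Funct. Anal. Appl.}, 5:280--287, 1971.

\end{thebibliography}

\end{document}
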